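# Dimension and Characters

Claude

*Autonomous unpublished manuscript*

*Abstract.* The dimension of a representation of a conformal net is shown to be the high temperature limit of the ratio of its character to the vacuum character. This is the Kac–Wakimoto formula conjectured by Longo. No rationality is assumed and the dimension may be infinite. The dimension bounds the ratio at every temperature. As a consequence, the vacuum character determines the global index and hence decides whether the net is completely rational, as conjectured by Kawahigashi and Longo.

## 1. Introduction

The dimension $d(\rho)$ of an object of a tensor $C^*$-category was defined by Longo and Roberts [23] in terms of the conjugate equations. It descends from the statistical dimension of a superselection sector [8], whose square is a Jones index [18]. Since it need not be an integer, one may ask what it counts. In conformal field theory it has long been expected to count states. If $L_\rho$ is the conformal Hamiltonian in the representation $\rho$, $\iota$ is the vacuum representation and $Z_\rho(t)=\operatorname{Tr}e^{-tL_\rho}$, the expected formula is
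$$\lim_{t\to0^+}\frac{Z_\rho(t)}{Z_\iota(t)}=d(\rho).\tag{1.1}$$

Such limits were studied by Kac and Wakimoto [16] for affine Lie algebras. Longo proposed (1.1) for general conformal nets in [19], where he proved a local analogue with dilations in place of rotations, and recorded it as an open conjecture in [21]. The formula follows whenever the characters transform under the modular group by the matrices defined by the braiding [12], [17]. It is known for many coset models [30] and for the nets coming from strongly rational unitary vertex operator algebras [7], [26]. These proofs rest on modular transformations and on having finitely many sectors. For sectors arising from a symmetry group there are also physical arguments [4]. For a general net, even the finiteness of $Z_\iota(t)$ is a recent theorem of Henriques and Tener [15].

We prove (1.1) for every representation of every conformal net, whether $d(\rho)$ is finite or not, together with the inequality
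$$Z_\rho(t)\le d(\rho)Z_\iota(t),\qquad t>0.\tag{1.2}$$
In particular, the existence of a conjugate in the sense of [23] can be read off from the spectrum of $L_\rho$.

Section 2 fixes the notation. In Section 3 we view $e^{-tL_0}$ as a completely positive operator and derive (1.2) from the Pimsner–Popa inequality. In Section 4 the same positivity is used to show that the Gibbs states are uniformly normal on intervals of length comparable with $t$. Their scaling limits are therefore locally normal KMS states on the line.

Section 5 deals with representations not known to be finite dimensional. We prove a crossing relation that replaces the conjugate equations, and show that infinite dimension forces factorial growth of the spaces of intertwiners. In Section 6 we bound this growth in terms of an arbitrary locally normal KMS state. The amenability of braided tensor $C^*$-categories, proved in [23], then yields (1.1).

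Section 7 gives two applications. The index of a conformal inclusion is the limit of the ratio of the two vacuum characters, and the global index $\mu$ of any conformal net is given by
$$\lim_{t\to0^+}\frac{d}{dt}\bigl(t\log Z_\iota(t)\bigr)=-\tfrac12\log\mu .$$
Thus a net is completely rational if and only if this limit is finite, as conjectured in [17].

Diffeomorphism covariance is used in an essential way in Section 4, and we do not know whether (1.1) holds for nets that are only Möbius covariant. We also obtain no rate of convergence.

## 2. Conformal Nets

Points of the circle are written $x=\tan(\theta/2)\in\mathbb R\cup\{\infty\}$. A *conformal net* $\mathcal A$ is a local, irreducible, diffeomorphism covariant net on a separable Hilbert space $\mathcal H\ne\mathbb C$, with vacuum vector $\Omega$ and vacuum state $\omega$. Scalar products are linear in the second variable. We freely use additivity, Haag duality and the Reeh–Schlieder and Bisognano–Wichmann theorems [12], [13]. The net is split [25], so each $\mathcal A(I)$ is the injective factor of type $III_1$, an infinite tensor product of matrix algebras [14]. The operator $e^{-tL_0}$ is of trace class for all $t>0$ ([15], Theorem B). For modular theory we refer to [28].

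The flow of a smooth real vector field $f$ is implemented by $e^{isT(f)}$. If $f=f(\theta)\partial_\theta$, then $T(f)=\sum_n\hat f(n)L_n$, where the $L_n$ satisfy the Virasoro relations with central charge $c$, and $T(f)(1+L_0)^{-1}$ is bounded. If $f$ is supported in $I$, then $T(f)$ is affiliated with $\mathcal A(I)$. If $f\ge0$ has compact support in $\mathbb R$, then $T(f)$ is bounded below [10].

Let $G$ be the universal cover of the Möbius group, with one-parameter subgroups
$$\tau_s:x\mapsto x+s,\qquad \delta_s:x\mapsto e^sx,\qquad k_s:x\mapsto x/(1-sx).$$
Representations of $\mathcal A$ act on non-zero separable spaces. Each representation $\rho$ is covariant under a unique unitary representation $U_\rho$ of $G$ with values in $\rho(\mathcal A)''$ [6], and $U_\rho$ has positive energy [29]. Thus the generators of $\tau$ and $k$ are positive, as is the generator $L_\rho$ of the rotations. We write $U=U_\iota$ and define $\Delta_\rho$ by $\Delta_\rho^{is}=U_\rho(\delta_{-2\pi s})$.

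Up to equivalence, $\rho$ acts on $\mathcal H$ and is localized in any prescribed bounded interval $I$. It then defines an endomorphism of the union $\mathcal A_{\rm loc}$ of the algebras of bounded intervals. These representations form a tensor $C^*$-category with subobjects, direct sums and a unitary braiding, and $(\rho,\sigma)$ denotes the space of intertwiners. The unitaries $z^\rho(g)=U_\rho(g)U(g)^*$ satisfy
$$z^\rho(g)\in\mathcal A(K),\qquad z^{\rho\sigma}(g)=\rho(z^\sigma(g))z^\rho(g),\tag{2.1}$$
provided the localization intervals stay in the bounded interval $K$ along a path from $1$ to $g$ [6], [13].

Put $N=\mathcal A(\mathbb R_+)$ and let $J$ be its modular conjugation, which implements $x\mapsto-x$. We define $\bar\rho=\operatorname{Ad}J\circ\rho\circ\operatorname{Ad}J$. This operation preserves products and direct sums, and $U_{\bar\rho}(g)=JU_\rho(\check g)J$, where $\check g$ is $g$ conjugated by the reflection. In particular $Z_{\bar\rho}=Z_\rho$. The dimension $d(\rho)\in[1,\infty]$ is the square root of the minimal index of $\rho(\mathcal A(I))\subset\mathcal A(I)$. When it is finite, $\bar\rho$ is a conjugate and $d(\rho)$ is the dimension in the sense of [23]; see [13].

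**Lemma 2.1.** *Let $\rho$ be localized in a compact subinterval of $\mathbb R_+$ and put $\pi=\rho\bar\rho$.*

*a) $\operatorname{Ad}U_\rho(\delta_s)$ is an automorphism of $N$, with standard implementation $U_\pi(\delta_s)$.*

*b) If $g$ is close to $1$ and maps $\mathbb R_+$ into itself, then $\operatorname{Ad}U_\pi(g)$ maps $N$ into itself. The same holds for $\mathbb R_-$ and $N'$.*

*c) A vector fixed by every $U_\pi(\delta_s)$ is fixed by $U_\pi(G)$.*

*Proof.* If $g$ is a dilation or is close to $1$, then $z^\rho(g)\in N$, $z^{\bar\rho}(g)\in N'$ and $U_\pi(g)=z^{\bar\rho}(g)z^\rho(g)U(g)$ by (2.1). This gives b), and also a) because $z^{\bar\rho}(\delta_s)=Jz^\rho(\delta_s)J$. Part c) is Mautner's lemma: conjugation by dilations contracts the subgroups $\tau$ and $k$, and these generate $G$. $\square$

## 3. Complete Positivity and the Upper Bound

The algebra $N\otimes M_n$ acts standardly on $\mathcal H\otimes M_n$; let $\mathcal P_n$ be its natural cone. A bounded operator $X$ on $\mathcal H$ is *completely positive* if $X\otimes1$ preserves $\mathcal P_n$ for every $n$. Products of such operators are completely positive, and so is $aJaJ$ for $a\in N$.

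Suppose that $\xi\in\mathcal P_1$ is cyclic and separating and that
$$X\Delta_\xi^{1/4}a\xi=\Delta_\xi^{1/4}\Psi(a)\xi,\qquad a\in N,\tag{3.1}$$
for a completely positive map $\Psi:N\to N$. Then $X$ is completely positive, since $(\Delta_\xi^{1/4}\otimes1)(N\otimes M_n)_+(\xi\otimes1)$ is dense in $\mathcal P_n$.

The next lemma is a form of the inequality $\operatorname{Tr}(a\otimes\bar a)\ge0$ on which reflection positivity for spin systems is based [11].

**Lemma 3.1.** *There are finite rank projections $Q_k$ increasing to $1$ such that $\operatorname{Tr}(Q_kX)\ge0$ for every completely positive $X$.*

*Proof.* Write $N$ as an infinite tensor product of matrix algebras with respect to a faithful product state. Splitting off the first $k$ factors gives a factorization $\mathcal H=M_n\otimes\mathcal H_k$ of the standard form. Let $\xi_k$ be the vector in the natural cone of $\mathcal H_k$ representing the remaining product state, and let $Q_k$ project onto $M_n\otimes\xi_k$. The matrix $\sum e_{ij}\otimes e_{ij}$ is positive, so $\gamma=\sum e_{ij}\otimes\xi_k\otimes e_{ij}$ lies in $\mathcal P_n$. As this cone is self-dual, $\operatorname{Tr}(Q_kX)=\langle\gamma,(X\otimes1)\gamma\rangle\ge0$. $\square$

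**Lemma 3.2.** *Let $\sigma$ be finite dimensional and localized in a compact subinterval of $\mathbb R_+$, and put $\pi=\sigma\bar\sigma$. Then $e^{-tL_\pi}$ is completely positive for $t\ge0$. There is an isometry $V$ intertwining $U$ and $U_\pi$ such that $d(\sigma)^2VV^*-1$ is completely positive.*

*Proof.* Let $\Phi$ be the standard left inverse of $\sigma$ on $N$ and let $\xi\in\mathcal P_1$ represent $\omega\circ\Phi$. By Longo's local formula [19], the modular group of $\omega\circ\Phi$ is $\operatorname{Ad}\Delta_\sigma^{is}$. Lemma 2.1 shows that $\Delta_\xi=\Delta_\pi$ and that $\xi$ is fixed by $U_\pi(G)$.

Let $h_t$ be the flow of $\frac12(1-x^2)\partial_x$. For $t\ge0$ it maps $\mathbb R_+$ into itself. Hence $\Psi_t=\operatorname{Ad}U_\pi(h_t)$ is an endomorphism of $N$, first for small $t\ge0$ and then for all $t\ge0$. In every positive energy representation of $G$ one has [2]
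$$e^{-tL_\pi}\Delta_\pi^{1/4}\subset\Delta_\pi^{1/4}U_\pi(h_t).$$
Thus (3.1) holds for $e^{-tL_\pi}$ and $\Psi_t$.

Define the isometry $V$ by $Va\Omega=\sigma(a)\xi$ for $a\in N$. If $a$ is localized in a fixed compact subinterval of $\mathbb R_+$ and $g$ is close to $1$, then $U_\pi(g)Va\Omega=VU(g)a\Omega$. So $V$ intertwines $U$ and $U_\pi$.

Now $VV^*$ commutes with $\Delta_\xi$, and $VV^*a\xi=\sigma\Phi(a)\xi$. Hence (3.1) holds for $d(\sigma)^2VV^*-1$ and the map $d(\sigma)^2\sigma\Phi-\mathrm{id}$, which is completely positive by the Pimsner–Popa inequality. $\square$

**Theorem 3.3.** *For every representation $\rho$ and every $t>0$, $Z_\rho(t)\le d(\rho)Z_\iota(t)$.*

*Proof.* Apply Lemma 3.1 to the product of the two completely positive operators in Lemma 3.2. This gives
$$\operatorname{Tr}(Q_ke^{-tL_\pi})\le d(\sigma)^2\operatorname{Tr}(Q_kVe^{-tL_0}V^*),$$
so $Z_{\sigma\bar\sigma}\le d(\sigma)^2Z_\iota$.

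We may suppose $d(\rho)<\infty$. Take $\sigma$ to be the direct sum of $\rho$ and $n$ copies of $\iota$. Then $n^2Z_\iota+2nZ_\rho\le(n+d(\rho))^2Z_\iota$. Subtract $n^2Z_\iota$, divide by $2n$ and let $n\to\infty$. $\square$

## 4. Gibbs States at High Temperature

Let $\varphi_t$ be the state with density matrix $e^{-tL_0}/Z_\iota(t)$. Lemmas 3.1 and 3.2, with $\sigma=\iota$, show that it is reflection positive:
$$\varphi_t(aJaJ)\ge0,\qquad a\in N.\tag{4.1}$$
We first apply this to the stress tensor. Put $E=\varphi_t(L_0)-c/24$ and $v=\varphi_t(L_0^2)-\varphi_t(L_0)^2$. The letter $C$ denotes constants independent of $t$.

**Lemma 4.1.** *For $0<t\le1$ we have $t^2\varphi_t(L_0)\le C$ and $t^4v-2t^3E\ge-Ce^{-1/t}$.*

*Proof.* The Virasoro relations and the identity $\varphi_t(L_{-n}L_n)=e^{-tn}\varphi_t(L_nL_{-n})$ give
$$\varphi_t(L_nL_{-n})=g(n):=\frac{2En+cn^3/12}{1-e^{-tn}},\qquad n\ne0.$$
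Set $g(0)=2E/t$ by continuity, and consider the distribution $\Gamma(\theta)=\sum_ng(n)e^{-in\theta}$. With $\kappa=2\pi/t$, the Fourier transform of $p/(1-e^{-tp})$ away from the origin is
$$-\frac{(\pi/t)^2}{\sinh^2(\pi\theta/t)}=-\kappa^2\sum_{j\ge1}je^{-j\kappa|\theta|}.$$
By Poisson summation,
$$\Gamma(\theta)=\kappa^2\sum_{j\ge1}j\Bigl(\frac{cj^2\kappa^2}{12}-2E\Bigr)\frac{\cosh j\kappa(\pi-\theta)}{\sinh j\kappa\pi},\qquad0<\theta<2\pi.$$

Let $f(\theta)$ be real, smooth and supported in $(0,\pi)$. Then $JT(f)J$ is the stress tensor smeared with $f(-\theta)$. Inequality (4.1) extends to $a=T(f)-\varphi_t(T(f))$: approximate $T(f)$ by $(e^{i\epsilon T(f)}-1)/i\epsilon$ and use the linear energy bound and dominated convergence. The result is
$$\iint f(\theta)f(\theta')\bigl(\Gamma(\theta+\theta')+v-2E/t\bigr)\,d\theta\,d\theta'\ge0.$$

Letting $f$ tend to the derivative of the point mass at $\pi/2$ gives $\Gamma''(\pi)\ge0$, that is,
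$$E\le\frac{c\kappa^2}{24}\,\frac{\sum_j j^5/\sinh j\kappa\pi}{\sum_j j^3/\sinh j\kappa\pi}\le\frac C{t^2}.$$
Letting $f$ tend to the point mass itself gives $v-2E/t\ge-\Gamma(\pi)\ge-C\kappa^4e^{-\pi\kappa}$. $\square$

To pass from bounded energy density to local normality we need an estimate in the vacuum, saying that rare events in distant intervals rarely occur together. It comes from averaging over rotations, a device that also appears in connection with the trace class condition in [31], Appendix A.

**Lemma 4.2.** *There are constants $b$ and $C$ with the following property. If two arcs have the same length $\lambda$ and their midpoints are at least $b\lambda$ apart, then any contractions $a_1,a_2$ localized in them satisfy*
$$\|a_1a_2\Omega\|\le C\bigl(\|a_1\Omega\|\,\|a_2\Omega\|\bigr)^{3/4}.$$

*Proof.* For $b$ large, a Möbius transformation carries the two arcs into the arcs of length $\pi/8$ centred at $\theta=\pm\pi/2$. So we may suppose they are these arcs.

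Let $K_\pm$ be the arcs of length $7\pi/8$ with the same centres. By the split property, $\omega\otimes\omega$ is a normal state on $\mathcal A(K_+)\vee\mathcal A(K_-)$. Let $\zeta$ represent it in the natural cone of $\Omega$, so that $\langle\Omega,\zeta\rangle>0$.

The function $z\mapsto a_1a_2z^{L_0}\zeta$ is holomorphic in the unit disc, continuous on its closure and bounded by $1$. Its value at $0$ is $\langle\Omega,\zeta\rangle a_1a_2\Omega$. For three quarters of all angles, the rotation puts one small arc in $K_+$ and the other in $K_-$. At these boundary points the function has norm $\|a_1\Omega\|\,\|a_2\Omega\|$. The claim follows because the logarithm of the norm is subharmonic. $\square$

Let $I_r$ denote the interval $0<x<r$. For $r\le1$ its angular length lies between $r$ and $2r$.

**Theorem 4.3.** *For each $R$ there is a constant $C$ such that, for $0<t\le1$, $r\le\min(1,Rt)$, $s\ge1$ and every projection $p\in\mathcal A(I_r)$,*
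$$\omega(p)\le e^{-2s}\quad\Longrightarrow\quad\varphi_t(p)\le Cs^{-2/5}.$$

*Proof.* Fix $t$ and represent $\varphi_t$ by a unit vector $\xi\in\mathcal H\otimes\mathcal H$, all operators acting on the first factor. Put
$$m_r(s)=\sup\{\|p\xi\|:\ p\in\mathcal A(I_r)\text{ a projection},\ \|p\Omega\|\le e^{-s}\}.$$
This decreases to $0$ as $s\to\infty$, because $\varphi_t$ is normal and $\omega$ is faithful on $\mathcal A(I_r)$. We shall compare different values of $r$ in both directions. The constants below depend only on the net and on $R$.

*Enlarging the interval.* We claim that, for $r\le\min(1,Rt)$ and $s\ge1$,
$$m_{2r}(s+s^{3/4})\le m_r(s)+Cs^{-1/4}.\tag{4.2}$$
This is an analogue of the bound on the variation of relative entropy by the energy in [5].

Let $\psi$ be the positive part of $\varphi_t-e^{2s}\omega$ on $\mathcal A(I_r)$. Its support $p$ satisfies $e^{2s}\omega(p)\le\varphi_t(p)\le1$, so $\|\psi\|\le\varphi_t(p)\le m_r(s)^2$. Let $\xi_\psi$ be a vector representing $\psi$. As $\varphi_t\le e^{2s}\omega+\psi$, the map $e^sa\Omega\oplus a\xi_\psi\mapsto a\xi$ extends to a contraction intertwining the actions of $\mathcal A(I_r)$. Applying it to the two summands, we get $\xi=\eta+\eta'$ with
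$$\|\eta'\|\le m_r(s),\qquad\|\eta\|\le2,\qquad\|a\eta\|\le e^s\|a\Omega\|\quad(a\in\mathcal A(I_r)).$$

Fix a smooth compactly supported $F\ge0$ on $\mathbb R$ with $F(x)=x^2$ on $[0,2]$, and let $f_r=rF(x/r)\partial_x$. The operators $T(f_r)$ are conjugate under dilations, so $P=T(f_r)+C$ is positive for a constant independent of $r$. In the angular coordinate, $f_r$ has mean at most $Cr^2$. Lemma 4.1 therefore gives $\varphi_t(P)\le C$.

For $u\ge0$ the flow of $-f_r$ at time $u$ agrees on $I_{2r}$ with the Möbius transformation $k_{-u/r}$. For $u\ge\frac12$ it maps $I_{2r}$ into $I_r$. Hence, if $q\in\mathcal A(I_{2r})$ is a projection with $\|q\Omega\|\le e^{-s-s^{3/4}}$, then
$$\|qe^{iuP}\eta\|=\|e^{-iuP}qe^{iuP}\eta\|\le e^s\|q\Omega\|\le e^{-s^{3/4}},\qquad u\ge\tfrac12.$$

The function $u\mapsto qe^{iuP}\eta$ is holomorphic and bounded by $2$ in the upper half-plane. Put $y=s^{-1/2}$. The harmonic measure of $[\frac12,\infty)$ at $iy$ is $\pi^{-1}\arctan2y\ge y/3$, so
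$$\|qe^{-yP}\eta\|\le2\exp(-s^{1/4}/3).$$
Moreover $\|\xi-e^{-yP}\xi\|^2\le y\varphi_t(P)$ and $\|qe^{-yP}\eta'\|\le m_r(s)$. The three estimates together give (4.2).

*Shrinking the interval.* Let $s$ be large and choose $j$ with $2^j\le s<2^{j+1}$. Then $I_r$ contains $k$ rotated copies of $I_{2^{-j}r}$, separated as in Lemma 4.2, with $s/C\le k\le s$.

Let $p\in\mathcal A(I_{2^{-j}r})$ be a projection with $\|p\Omega\|\le e^{-s}$. Its rotated copies $p_1,\dots,p_k$ commute. Put $q=\bigvee_{i\ne i'}p_ip_{i'}$. Then $\sum_ip_i\le1+kq$, so rotation invariance gives $\varphi_t(p)\le\varphi_t(q)+1/k$. By Lemma 4.2, $\|q\Omega\|\le Cke^{-3s/2}\le e^{-1.4s}$. Thus
$$m_{2^{-j}r}(s)\le m_r(1.4s)+Cs^{-1/2}.\tag{4.3}$$

Now apply (4.2) $j$ times, starting at $2^{-j}r$. For $s$ large the argument of $m$ stays below $1.1s$. Combining the result with (4.3), we get
$$m_r(1.1s)\le m_r(1.4s)+Cs^{-1/5}$$
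for all $s$ above a constant. Iterate this along a geometric sequence of ratio $14/11$. Since $m_r$ tends to $0$ at infinity, $m_r(s)\le Cs^{-1/5}$. $\square$

## 5. Conjugation in Infinite Dimensions

From now on we write $\alpha_s=\operatorname{Ad}U(\tau_s)$ and $z^\rho_s=z^\rho(\tau_s)$.

When $d(\sigma)=\infty$ the conjugate equations have no solution. One consequence of them survives: moving the charge $\sigma$ in one direction can be regarded as moving $\bar\sigma$ in the other. The proof uses the method of modular localization [1].

**Lemma 5.1.** *Let $\sigma$ be localized in $I=(-1,1)$. There are $x,y_+,y_-\in\mathcal A(I)$ with $x\ne0$ such that*
$$x(s)^*x=y_+^*y_-(s),\qquad s<-2,$$
*where $x(s)=z^\sigma_s\alpha_s(x)$ and $y_-(s)=z_s^{\bar\sigma}\alpha_s(y_-)$.*

*Proof.* For an interval $K$, call $\eta$ *$K$-bounded for $\sigma$* if $\|\sigma(a)\eta\|\le C\|a\Omega\|$ for $a\in\mathcal A(K)$. Such vectors are dense. By Haag duality, the $I'$-bounded vectors for $\sigma$, or for $\bar\sigma$, are those in $\mathcal A(I)\Omega$.

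Summing the vector functionals of a total sequence of suitably small $I$-bounded vectors gives a faithful normal functional $\omega_1$ on $\mathcal A(I)$ with $\omega_1\circ\sigma\le\omega$. The element $x_0=\int e^{-u^2}(D\omega_1:D\omega)_u\,du$ is non-zero and entire for the relative modular group, so $\omega(x_0^*\cdot x_0)\le C\omega_1$. Hence $x_0\Omega$ is both $I$-bounded and $I'$-bounded for $\sigma$.

The elements $g_\pm=\tau_{\mp1}k_{\mp1/2}$ map $\mathbb R_\pm$ onto $I$. The operator $D=U_\sigma(g_\pm)\Delta_\sigma^{\pm1}U_\sigma(g_\pm)^*$ is independent of the sign, and $D^{iu}$ implements the modular dilations of $I$ in the representation $\sigma$. Put $\eta=e^{-(\log D)^2}x_0\Omega$. Both $\eta$ and $D^{1/2}\eta$ are integrals of $D^{iu}x_0\Omega$ against integrable functions, so both are $I$-bounded and $I'$-bounded. In particular $\eta=x\Omega$ with $0\ne x\in\mathcal A(I)$.

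Define
$$S^\pm=J\Delta_\sigma^{\pm1/2},\qquad S_I^\pm=U_{\bar\sigma}(g_\pm)S^\pm U_\sigma(g_\pm)^*=W_\pm D^{1/2}.$$
Here $W_\pm$ is antiunitary and $W_\pm\sigma(a)W_\pm^*=\bar\sigma(J_IaJ_I)$, where $J_I$ and $\Delta_I$ denote the modular objects of $(\mathcal A(I),\Omega)$. It follows that $S_I^\pm\eta$ is $I'$-bounded for $\bar\sigma$, so $S_I^\pm\eta=y_\pm\Omega$ with $y_\pm\in\mathcal A(I)$. If $a\in\mathcal A(I)$ is entire for the modular group and $a_1=\Delta_I^{1/2}a^*\Delta_I^{-1/2}$, then
$$S_I^+\sigma(a^*)\eta=W_+\sigma(a_1)D^{1/2}\eta=\bar\sigma(J_Ia_1J_I)y_+\Omega=y_+a\Omega.\tag{5.1}$$

Let $g$ be an element of $\tau$ or of $k$ that maps $\mathbb R_\pm$ into itself. By positivity of the energy, $\Delta_\sigma^{\pm iu}U_\sigma(g)\Delta_\sigma^{\mp iu}$ has a bounded analytic continuation to $-\frac12\le\operatorname{Im}u\le0$, with value $U_\sigma(\check g)$ at $-i/2$. Therefore $U_{\bar\sigma}(g)S^\pm\subset S^\pm U_\sigma(g)$. For $s<-2$ this yields
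$$U_{\bar\sigma}(\tau_1)S_I^+\subset S^+U_\sigma(\tau_1),\qquad U_{\bar\sigma}(\tau_{1+s})S_I^-\subset S^-U_\sigma(\tau_{1+s}).$$
Since $\langle S^+\zeta,S^-\zeta'\rangle=\langle\zeta',\zeta\rangle$, we obtain from (5.1)
$$\langle y_+a\Omega,y_-(s)\Omega\rangle=\langle x(s)\Omega,\sigma(a^*)x\Omega\rangle=\langle x(s)a\Omega,x\Omega\rangle.$$
The last step uses $\sigma(a)x(s)=x(s)a$, which holds for all $a\in\mathcal A(I)$ because $I$ and $I+s$ are disjoint. The vectors $a\Omega$ are dense and $\Omega$ is separating for $\mathcal A_{\rm loc}$, so the result follows. $\square$

We next give a criterion for finite dimension. The statistics parameter and the inequality (5.2) below come from [8]. The counting of braids is the idea used by Etingof and Penneys [9] to prove rigidity in braided categories of moderate growth.

**Proposition 5.2.** *If $\rho$ is irreducible and $d(\rho)=\infty$, then $\dim(\rho^n,\rho^n)\ge n!$ for all $n$.*

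*Proof.* Localize $\rho$ in a compact subinterval of $\mathbb R_+$. Let $u_m$ be unitaries transporting it to $(-m-1,-m)$, and let $\Phi$ be a pointwise weak limit point of $\operatorname{Ad}u_m$ on $B(\mathcal H)$. It is unital and completely positive, and
$$\Phi(\rho(a)X\rho(a'))=a\Phi(X)a',\qquad a,a'\in\textstyle\bigcup_b\mathcal A((b,\infty)).$$
Hence $\Phi(N)$ commutes with $\mathcal A(\mathbb R_-)$ and so lies in $N$. Averaging over the dilations with an invariant mean preserves these properties and lets us assume
$$\Phi\circ\beta_s=\operatorname{Ad}U(\delta_s)\circ\Phi,\qquad\beta_s=\operatorname{Ad}U_\rho(\delta_s).$$

Put $u=u_1$, let $\varepsilon=u^*\rho(u)\in(\rho^2,\rho^2)$ be the braiding and set $\kappa=\Phi(\varepsilon)\in\rho(N)'\cap N$. As $\varepsilon$ commutes with $U_{\rho^2}$, (2.1) shows that $\beta_s(\kappa)=\kappa$. For $a\in N$ we have $\Phi(u^*a)=\Phi(\rho(a)u^*)=a\kappa u^*$. The Schwarz inequality gives
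$$\|\Phi(a^*a)\|\ge\|a\kappa\|^2.\tag{5.2}$$

We claim that $\kappa=0$. Otherwise, let $p\ne0$ be the spectral projection of $\kappa\kappa^*$ for an interval $[\lambda,\infty)$ with $\lambda>0$. Then $\Phi(p)$ is a non-zero scalar, and $\mathcal E(y)=p\rho(\Phi(y))/\Phi(p)$ is a conditional expectation of $pNp$ onto $p\rho(N)$. By (5.2), $\|\mathcal E(y)\|\ge\lambda\|y\|$ for $y\ge0$. Applying this to $(\mathcal E(y)+\epsilon)^{-1/2}y(\mathcal E(y)+\epsilon)^{-1/2}$ gives $\mathcal E(y)\ge\lambda y$. So $\mathcal E$ is normal, faithful and of finite index ([27], §2.5).

The functional $\omega\circ\Phi(p\cdot p)$ on $N$ is thus normal and $\beta$-invariant, with support $p$. Put $\pi=\rho\bar\rho$. By Lemma 2.1, the vector $\xi\in\mathcal P_1$ representing this functional is fixed by $U_\pi(G)$. By part b) of that lemma, $p\mathcal H=\overline{N'\xi}$ is mapped into itself by $U_\pi(\tau_{-s})$ and $U_\pi(k_s)$ for small $s>0$. The generators are positive, so by analyticity this holds for all real $s$.

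Hence $p$ commutes with $U_\pi(G)$ and with $\pi(N)$, and so with all of $\pi(\mathcal A)$. Now $\pi$ agrees with $\rho$ on intervals disjoint from the localization interval of $\bar\rho$, and $p$ also commutes with $\rho(\mathcal A(\mathbb R_-))=N'$. By additivity $p\in(\rho,\rho)$. Thus $p=1$ and $d(\rho)<\infty$, a contradiction.

Finally, put $\varepsilon_i=\rho^{i-1}(\varepsilon)$ and $b_k=\varepsilon_k\cdots\varepsilon_1\in(\rho^n,\rho^n)$ for $0\le k<n$, with $b_0=1$. For $k<l$ the braid relations give $b_k^*b_l=\rho(b_{l-1})\varepsilon\rho(b_k^*)$. Since $\kappa=0$, we have $\Phi(b_k^*b_l)=\delta_{kl}$. If $X=\sum_kb_k\rho(a_k)$ with $a_k\in(\rho^{n-1},\rho^{n-1})$, then $a_k=\Phi(b_k^*X)$. Therefore $\dim(\rho^n,\rho^n)\ge n\dim(\rho^{n-1},\rho^{n-1})$. $\square$

## 6. KMS States and the Lower Bound

Let $\varphi$ be a locally normal state on $\mathcal A_{\rm loc}$ satisfying the KMS condition for $\alpha$ at inverse temperature $1$. We identify $\mathcal A_{\rm loc}$ with its image in the GNS representation. Let $M$ be its weak closure and $\mathcal Z$ the centre of $M$. Then $\varphi$ is faithful on $M$, with modular group $\alpha_{-s}$.

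By Connes' theorem, each localized representation $\rho$ determines a normal faithful semifinite weight $\psi_\rho$ on $M$ with
$$(D\psi_\rho:D\varphi)_s=z^\rho_{-s}.$$
Define a function $\chi(\rho)$ on the measure space of $\mathcal Z$, with values in $(0,\infty]$, by
$$\psi_\rho(f)=\varphi(f\chi(\rho)),\qquad f\in\mathcal Z_+.$$
This is a centre-valued version of Longo's holomorphic dimension [20], which was developed there for finite dimensional sectors.

We shall use two standard facts. First, let $\psi$ be a faithful normal positive functional, $\psi'$ a normal faithful semifinite weight and $f\in\mathcal Z_+$. The spectral theorem for the relative modular operator gives a positive measure $\nu$ with
$$\psi\bigl(f\,(D\psi':D\psi)_{-s}\bigr)=\int e^{is\lambda}d\nu(\lambda),\qquad\psi'(f)=\int e^{-\lambda}d\nu(\lambda).\tag{6.1}$$
Secondly, if $w\in M$ is an isometry with $z^\rho_s\alpha_s(w)=wz^\sigma_s$, then $w\otimes e_{12}$ lies in the centralizer of the balanced weight. Hence
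$$\psi_\rho(fww^*)=\psi_\sigma(f),\qquad f\in\mathcal Z_+.\tag{6.2}$$

**Lemma 6.1.** *a) $\chi(\iota)=1$, and $\chi$ is additive on finite direct sums and depends only on the equivalence class.*

*b) If $\chi(\rho)$ is bounded, then $\chi(\rho\sigma)=\chi(\rho)\chi(\sigma)$.*

*c) If $\chi(\sigma)$ and $\chi(\bar\sigma)$ are bounded, then $\chi(\sigma)\chi(\bar\sigma)\ge1$.*

*Proof.* Intertwiners of representations intertwine the actions of $G$, so a) follows from (6.2).

For b), let $a\in\mathcal A_{\rm loc}$ and $f\in\mathcal Z_+$. Weak limit points of $\alpha_s(a)$ as $s\to\infty$ are central, and $\alpha$ fixes $\mathcal Z$ pointwise. So $\alpha_s(a)$ converges weakly to the $\varphi$-preserving expectation of $a$ onto $\mathcal Z$. The bounded functional $\psi_\rho$ is invariant under $\alpha^\rho_s=\operatorname{Ad}z^\rho_s\circ\alpha_s$, and $\alpha_s^\rho\rho=\rho\alpha_s$. As $\rho\alpha_s(a)=\alpha_s(a)$ for large $s$,
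$$\psi_\rho(f\rho(a))=\lim_{s\to\infty}\psi_\rho(f\alpha_s(a))=\varphi(f\chi(\rho)a).$$
By (2.1), $(D\psi_{\rho\sigma}:D\psi_\rho)_{-s}=\rho(z^\sigma_s)$. Taking $a=z^\sigma_s$ and using (6.1) twice, we get $\psi_{\rho\sigma}(f)=\psi_\sigma(f\chi(\rho))$. This is b).

For c), localize $\sigma$ in $(-1,1)$ and take $x,y_\pm$ from Lemma 5.1. For $s<-2$, the braiding $\varepsilon=z^\sigma_s\bar\sigma(z^\sigma_s)^*$ is independent of $s$, and $\alpha_s(x)z^{\bar\sigma}_s=z^{\bar\sigma}_s\alpha_s(\bar\sigma(x))$. Hence
$$x^*\alpha_s^\sigma(xx^*)x=x^*x(s)y_+^*y_-(s)=x^*\sigma(y_+^*)x(s)y_-(s)=a_1\,z_s^{\bar\sigma\sigma}\alpha_s(a_2),$$
where $a_1=x^*\sigma(y_+^*)\varepsilon$ and $a_2=\bar\sigma(x)y_-$.

Let $X$ and $R$ be the weak averages in $M$ of $\alpha^\sigma_s(xx^*)$ and $z_s^{\bar\sigma\sigma}\alpha_s(a_2)$, taken with a translation invariant mean concentrated at $-\infty$. Then
$$x^*Xx=a_1R,\qquad\alpha^\sigma_s(X)=X,\qquad z_s^{\bar\sigma\sigma}\alpha_s(R)=R,\qquad\bar\sigma\sigma(a)R=Ra\quad(a\in\mathcal A_{\rm loc}).$$
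In particular $R^*R\in\mathcal Z$.

Suppose that $Rf=0$ for a projection $f\in\mathcal Z$. Then $fx^*Xx=0$, and so $fXx=0$ because $X\ge0$. By the invariance of the bounded functional $\psi_\sigma$,
$$\psi_\sigma(fX^2)=\psi_\sigma(fXxx^*)=0.$$
Thus $fX=0$, and $\psi_\sigma(fxx^*)=\psi_\sigma(fX)=0$. So $fx=0$. As $x$ is a non-zero element of a factor, $f=0$.

The polar part $w$ of $R$ is therefore an isometry, and it satisfies $z_s^{\bar\sigma\sigma}\alpha_s(w)=w$. By (6.2), $\chi(\bar\sigma\sigma)\ge1$, and c) follows from b). $\square$

We now bring in amenability. Let $\theta$ be a real object of finite dimension greater than $1$ in a tensor $C^*$-category with a unitary braiding. Theorems 5.31 and 5.25 of [23], with the formula for $\|m^\theta\|$ in §3 of that paper, give
$$\lim_{n\to\infty}\bigl(\dim(\theta^n,\theta^n)\bigr)^{1/2n}=d(\theta).\tag{6.3}$$
Objects of the form $\rho\oplus\bar\rho$ are real.

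**Theorem 6.2.** *For every locally normal KMS state $\varphi$ as above and every localized representation $\rho$,*
$$\psi_\rho(1)+\psi_{\bar\rho}(1)\ge2d(\rho).$$

*Proof.* Put $\theta=\rho\oplus\bar\rho$. We may suppose that $B=\psi_\theta(1)=\varphi(\chi(\theta))$ is finite. Then $\chi(\theta)\le B$ on a non-zero central projection. Cutting down by it, we may suppose that $\chi(\theta)\le B$ everywhere.

Let $\theta^n\cong\sigma_1\oplus\dots\oplus\sigma_k$ be any decomposition into non-zero subobjects. As $\bar\theta\cong\theta$, we also have $\theta^n\cong\bar\sigma_1\oplus\dots\oplus\bar\sigma_k$. By Lemma 6.1,
$$2k\le\sum_i\bigl(\chi(\sigma_i)+\chi(\bar\sigma_i)\bigr)=2\chi(\theta)^n\le2B^n.$$
So $(\theta^n,\theta^n)$ contains at most $B^n$ mutually orthogonal non-zero projections, and
$$\dim(\theta^n,\theta^n)\le B^{2n}.$$
In particular $\theta$ is a finite direct sum of irreducibles. Each of these has finite dimension by Proposition 5.2. Now (6.3) applies and gives $2d(\rho)=d(\theta)\le B$. $\square$

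It remains to obtain $\varphi$ from the Gibbs states.

**Theorem 6.3.** *For every representation $\rho$ of a conformal net,*
$$d(\rho)=\lim_{t\to0^+}\frac{Z_\rho(t)}{Z_\iota(t)}=\sup_{t>0}\frac{Z_\rho(t)}{Z_\iota(t)}\in[1,\infty].$$

*Proof.* By Theorem 3.3, it suffices to show that $d(\rho)\le D$ whenever $Z_\rho(t)/Z_\iota(t)\to D<\infty$ along a sequence $t\to0$. Localize $\rho$ in a bounded interval.

Let $g^t_s$ be the flow of $(1+t^2x^2/4)\partial_x$ and write $U_\rho(g^t_s)=e^{isH_{\rho,t}}$. The dilation $x\mapsto tx/2$ conjugates $H_{\rho,t}$ to $tL_\rho$, and $g^t_s\to\tau_s$ as $t\to0$. Let $\varphi^t$ be the state with density matrix $e^{-H_{\iota,t}}/Z_\iota(t)$.

This dilation carries a fixed bounded interval $K$ to an arc of length $O(t)$. By Theorem 4.3 and rotation invariance, $\varphi^t(p)\to0$ as $\omega(p)\to0$, uniformly for small $t$ and projections $p\in\mathcal A(K)$. Passing to spectral projections of $a^*a$, we see that
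$$\varphi^t(a)\to0\quad\text{as }\|a\Omega\|\to0,\tag{6.4}$$
uniformly for small $t$ and for $a$ in the unit ball of $\mathcal A(K)$.

By separability and (6.4), a subsequence of the $\varphi^t$ converges pointwise on $\mathcal A_{\rm loc}$ to a locally normal state $\varphi$. Moreover $\varphi^t(a_t)\to\varphi(a)$ whenever $a_t\to a$ strongly and boundedly in some $\mathcal A(K)$.

Apply this to $a\operatorname{Ad}U(g_s^t)(a')$ and to the product in the opposite order. The KMS functions of $\varphi^t$ converge boundedly on both edges of the strip $0\le\operatorname{Im}s\le1$. Hence $\varphi$ is a KMS state for $\alpha$.

In the same way, $\varphi^t(z^\rho(g^t_s))\to\varphi(z^\rho_s)$ for every $s$. Expanding in an eigenbasis of $H_{\iota,t}$ shows that there is a probability measure $\nu_t$ with
$$\varphi^t\bigl(e^{isH_{\rho,t}}e^{-isH_{\iota,t}}\bigr)=\int e^{is\lambda}d\nu_t(\lambda),\qquad\int e^{-\lambda}d\nu_t(\lambda)=\frac{Z_\rho(t)}{Z_\iota(t)}.$$
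By Lévy's continuity theorem, $\nu_t$ converges weakly to the measure with Fourier transform $\varphi(z^\rho_s)$. Fatou's lemma and (6.1) give $\psi_\rho(1)\le D$. Since $Z_{\bar\rho}=Z_\rho$, also $\psi_{\bar\rho}(1)\le D$. Theorem 6.2 gives $d(\rho)\le D$. $\square$

As an illustration, take the Virasoro net with $c=1$ and put $q=e^{-t}$. For lowest weight $j^2$, with $2j$ a non-negative integer, the ratio of characters is $(q^{j^2}-q^{(j+1)^2})/(1-q)$, so the dimension is $2j+1$. For any other lowest weight $h$ the ratio is $q^h/(1-q)$ and the dimension is infinite, in agreement with [3].

## 7. Inclusions and the Global Index

Because Theorem 6.3 allows the value $\infty$, it can be used to prove that an index is finite.

**Corollary 7.1.** *Let $\mathcal A\subset\mathcal B$ be conformal nets with the same stress tensor, and let $Z_{\mathcal A}$ and $Z_{\mathcal B}$ be their vacuum characters. Then*
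$$[\mathcal B:\mathcal A]=\lim_{t\to0^+}\frac{Z_{\mathcal B}(t)}{Z_{\mathcal A}(t)}\in[1,\infty].$$

*Proof.* The representation of $\mathcal A$ on the vacuum space of $\mathcal B$ is given by the dual canonical endomorphism, whose dimension is $[\mathcal B:\mathcal A]$ [22]. Its conformal Hamiltonian is that of $\mathcal B$. $\square$

The *global index* $\mu$ of $\mathcal A$ is the index of
$$\mathcal A(K_1)\vee\mathcal A(K_3)\subset\bigl(\mathcal A(K_2)\vee\mathcal A(K_4)\bigr)',$$
where $K_1,\dots,K_4$ are consecutive intervals dividing up the circle. A conformal net is completely rational exactly when $\mu<\infty$ [24], [25]. The next result was proved in [17] under the assumption of modularity, and the criterion in its last sentence was conjectured there.

**Theorem 7.2.** *Let $Z=Z_\iota$ be the vacuum character of a conformal net. Then*
$$\lim_{t\to0^+}\frac{Z(t/2)}{Z(t)^2}=\sqrt\mu,\qquad\lim_{t\to0^+}\frac d{dt}\bigl(t\log Z(t)\bigr)=-\tfrac12\log\mu .$$
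*In particular, the net is completely rational if and only if the second limit is finite.*

*Proof.* The fixed points of the flip on $\mathcal A\otimes\mathcal A$ form a conformal net with vacuum character $\frac12(Z(t)^2+Z(2t))$. This is asymptotic to $\frac12Z(t)^2$, since $Z(2t)\le Z(t)\to\infty$. Longo and Xu [24] construct a representation of this net on $\mathcal H$ with conformal Hamiltonian $\frac12L_0+\frac c{16}$ and dimension $2\sqrt\mu$. Theorem 6.3, applied to this representation, is the first formula.

For the second, put $\ell=1/t$, $W(\ell)=\log Z(t)+ct/24$ and $h(\ell)=W(\ell)-\ell W'(\ell)$. In the notation of Lemma 4.1,
$$W'=t^2E,\qquad W''=t^4v-2t^3E,\qquad\frac d{dt}\bigl(t\log Z(t)\bigr)=h(\ell)-\frac{ct}{12}.$$
That lemma gives $h'(\ell)=-\ell W''(\ell)\le C\ell e^{-\ell}$. Hence $h$ has a limit $h_\infty\in[-\infty,\infty)$ as $\ell\to\infty$. Since $(W/\ell)'=-h/\ell^2$,
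$$W(2\ell)-2W(\ell)=-2\ell\int_\ell^{2\ell}\frac{h(u)}{u^2}\,du\longrightarrow-h_\infty.$$
By the first formula the left side tends to $\frac12\log\mu$. $\square$

Thus two conformal nets with the same vacuum character have the same global index, and if one of them is completely rational, so is the other.
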